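\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{algorithm}{Algorithm}

\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\dist}{dist}
\newcommand{\bits}{\{0,1\}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\Carry}{\mathsf{Carry}}
\newcommand{\Search}{\mathsf{Search}}

\begin{document}

\title{The Query Complexity of Local List-Decoding at Constant Rate}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An approximate local list-decoder recovers most bits of an $N$-bit message from a heavily corrupted encoding, reading few symbols for each bit. Dinur, Harsha, Kaufman, Livni Navon and Ta-Shma asked for such a decoder for a constant-rate ABNNR (derandomized direct product) encoding. Dikstein, Hopkins, Impagliazzo and Pitassi recently gave one with polylogarithmically many queries.

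We show that the optimal number of queries is $\Theta(\log N\log\log N)$. The upper bound is attained by explicit codes, including binary ones, built from Cayley high dimensional expanders. The lower bound holds for every constant-rate encoding in which each symbol depends on a bounded number of message bits.

We also prove a lower bound with no assumption on the encoding. Over a fixed alphabet, $q$ adaptive queries force length $N^{1+\Omega(1/q)}$, so constant rate requires $\Omega(\log N)$ queries. This holds even for erasures, and for erasures we give a matching $O(\log N)$-query decoder. The bound implies a tradeoff between input length and number of queries in black-box hardness amplification.
\end{abstract}

\section{Introduction}

We determine how local a list-decoder for a distance-amplifying code can be. In the encoding of Alon, Bruck, Naor, Naor and Roth~\cite{ABNNR}, one fixes a collection of constant-size subsets of $[N]$ and encodes $x\in\bits^N$ by its restrictions to these subsets. A linear number of subsets suffices, so the rate is constant. The encoding has no distance to speak of, and the decoder is only asked for an approximation of $x$.

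Below the unique-decoding radius this is a very local task: a majority vote among a constant number of symbols recovers a typical bit of $x$. Above it, the received word may be a mixture of the encodings of several messages. A few queries still give a short list of candidates for the restriction of $x$ to a small set. The difficulty is to choose from these lists consistently, so that all the answers come from one message.

Dinur, Harsha, Kaufman, Livni Navon and Ta-Shma~\cite{DHKLT} made this choice in polynomial time when the subsets come from a double sampler. Their algorithm reads the whole word. They posed local decoding as an open problem, and identified the unbounded diameter of a sparse sampler as the obstacle. We find the exact price of this obstacle, up to a constant factor. Call an encoding \emph{$t$-local} if each symbol depends on at most $t$ message bits.

\begin{theorem}[Main, informal; see Theorems~\ref{thm:upper} and~\ref{thm:local}]\label{thm:i1}
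For every $\eps>0$ there is an explicit constant-rate ABNNR encoding that is approximately locally list-decodable from a $(1-\eps)$-fraction of errors, with constant list size and
\[ O(\log N\log\log N) \]
queries. Conversely, for $\eps<1/2$ every $O(1)$-local encoding with constant rate and constant list size needs $\Omega(\log N\log\log N)$ queries. Both statements also hold for $O(1)$-local binary codes and a $(1/2-\eps)$-fraction of errors, where $\eps<1/4$.
\end{theorem}

\paragraph{Arbitrary encodings.}
One may hope that the diameter is an artifact of local encodings. If a symbol can depend on the whole message, it can carry a fingerprint telling the decoder which message it belongs to, and there is no graph left to cross. The usual lower bounds for local decoding do not exclude this, because approximate \emph{unique} decoding is possible with constant rate and constantly many queries. We show that no encoding escapes the logarithm.

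\begin{theorem}[Informal, see Theorem~\ref{thm:general}]\label{thm:i2}
Let a code over a fixed alphabet be approximately locally list-decodable from a $1/2$-fraction of errors with $q$ queries and list size at most $2^{N^{0.99}}$. Then its length is $\Omega(N^{1+\Omega(1/q)})$, and if its rate is constant then $q=\Omega(\log N)$. A binary code of rate $R$ that is decodable in this sense from a $(1/2-\eps)$-fraction of errors, with $\eps\le 0.24$ and $\eps R\ge N^{-o(1)}$, needs
\[ q=\Omega\left(\frac{\log N}{\eps^2\log(1/(\eps R))}\right). \]
\end{theorem}

The code may be nonlinear and the decoder may be adaptive.

\paragraph{Erasures.}
The $\Omega(\log N)$ bound already holds when bits are erased rather than changed, and there it is tight.

\begin{theorem}[Informal, see Theorems~\ref{thm:upper} and~\ref{thm:general}]\label{thm:i3}
For every erasure fraction in $(1/2,1)$, the optimal query complexity of a constant-rate binary approximately locally list-decodable code is $\Theta(\log N)$.
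\end{theorem}

Thus, for local encodings, errors cost a factor of $\Theta(\log\log N)$ more than erasures.

\subsection{Related work}

The closest work is that of Dikstein, Hopkins, Impagliazzo and Pitassi~\cite{DHIP}, who answered the question of~\cite{DHKLT} using high dimensional expanders. Their constant-rate binary codes are decodable from a $(1/2-\eps)$-fraction of errors with $(\log N)^{\exp(O(1/\eps^3))}$ queries. They also prove a lower bound of $\Omega(\log N/(\eps\log(1/R)))$ for locally computable encodings, and match it up to lower order factors over large alphabets at inverse polylogarithmic rate. We follow their general plan, which is to carry a list element from a random anchor to the requested position. Our results give the optimal number of queries at constant rate, and remove the assumption on the encoding from the logarithmic lower bound. Their decoders have an advantage that ours lack: they run in polylogarithmic time, whereas ours run in polynomial time.

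Impagliazzo, Jaiswal, Kabanets and Wigderson~\cite{IJKW} decode with constantly many queries at polynomial length. Guruswami and Kabanets~\cite{GK} treat linear length in the unique-decoding regime. Approximate local list-decoding from erasures was studied by Raskhodnikova, Ron-Zewi and Varma~\cite{RRV}.

Lower bounds of order $1/\eps^2$, which do not grow with $N$, are known for binary local list-decoding~\cite{SV,GSV,RSV}. Bounds that relate length to locality go back to Katz and Trevisan~\cite{KT}, and have been extended to relaxed locally decodable codes~\cite{GL,GGS}. These concern decoders that protect every message bit.

\subsection{The decoding algorithms}

The message is indexed by a group $G$. As in~\cite{GI,DHKLT}, voting gives most vertices $g\in G$ a short list of candidates for the message near $g$. As in~\cite{DHKLT}, we cluster each list at a radius for which the clusters are well separated, and match clusters of adjacent vertices. A small constant fraction of the matchings is faulty, so a path of length $\log N$ cannot simply be followed.

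Our graph has edges for both left and right multiplication, as in the left-right Cayley complexes of~\cite{DELLM}. The two kinds commute. Hence every path of right edges has many parallel copies, and these are distributed like the endpoints of an expander walk.

For errors we send the candidate along several parallel copies, recursively, in the spirit of von Neumann~\cite{vN}. Majority voting loses a constant factor in the error exponent at each level of the recursion, which we cannot afford. We therefore demand that the copies agree, and start over in the rare case that they do not. This is the principle of decision feedback~\cite{For}. The exponents now add up almost without loss, and error probability $2^{-\rho}$ costs $O(\rho)$ expected queries per edge. We take $\rho=O(\log\log N)$.

For erasures the faults are visible and the problem is one of fault-tolerant routing; see~\cite{BMVY,DHIP} for routing on high dimensional expanders. We follow the right edges and dodge faults by inserting random left edges. This leaves a left word to be undone, which we undo while inserting right edges, and so on. The words shrink geometrically.

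\subsection{The lower bounds}

For a local encoding, a noisy mixture of two codewords forces the decoder to compute the parity of $\Omega(\log N)$ bits from noisy observations. Parity of $D$ bits needs $\Omega(D\log D)$ such observations~\cite{FRPU}, and we give a direct argument in our setting.

For an arbitrary encoding we choose two random messages $x,x'$ whose encodings agree on a random sample of positions. The use of a sample comes from~\cite{KT}. A form of the pinning lemma~\cite{Mon,RT} shows that short advice cannot tell which of the two messages a typical bit belongs to. It remains to show that queries do not help. We give the decoder a symmetric mixture of the two codewords, such as their coordinatewise minimum. Then every decision tree is a short linear combination of events of the form ``both codewords equal $z$ on $J$''. Conditioning on such an event just adds $J$ to the sample, and a set $J$ of size $q$ lies in the sample anyway with probability $\Omega(R)^q$. Expanding in the sum and difference of two independent copies is a classical device in correlation inequalities~\cite{Gin}.

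\subsection{Derandomized direct products and hardness amplification}

A black-box hardness amplification is an approximately locally list-decodable code applied to truth tables~\cite{Tre}. Suppose it turns a function on $n$ bits that is hard on a tenth of its inputs into a function on $n'$ bits that cannot be predicted with advantage $\eps\le 0.24$. If $n'-n+\log(1/\eps)$ is at most a small constant times $n$, Theorem~\ref{thm:general} shows that the reduction makes
\[ \Omega\left(\frac{n}{\eps^2\,(n'-n+\log(1/\eps))}\right) \]
queries, even with $2^{0.99n}$ bits of advice. In particular, a reduction with constantly many queries needs $n'\ge(1+\Omega(1))n$, whatever the construction.

\subsection{Future directions}

For errors and arbitrary encodings, our bounds leave a gap between $\log N$ and $\log N\log\log N$. We also do not obtain a good dependence on $\eps$ in the constructions, and the rate is far below capacity. Finally, the decoders find a short word for a group element by breadth-first search. It would be interesting to reach the optimal number of queries in polylogarithmic time.

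\section{Preliminaries and Notations}

Logarithms are in base $2$, and $\dist$ is relative Hamming distance. Norms and inner products of functions are taken with respect to the underlying probability measure, which is uniform unless stated otherwise.

\subsection{Approximate local list-decoding}

\begin{definition}
Let $C:\bits^N\to\Sigma^M$. A $(q,L)$ \emph{decoder} is a distribution over families $(T_{a,i})_{a\in[L],i\in[N]}$ of decision trees of depth at most $q$ with Boolean outputs. Write $T_a(y)=(T_{a,i}(y))_{i\in[N]}$. The decoder \emph{$\delta$-approximately decodes $C$ from a $p$-fraction of errors} if, whenever $\dist(y,C(x))\le p$,
\[ \Pr\big[\exists a\in[L]:\ \dist(T_a(y),x)\le\delta\big]\ge 2/3. \]
For erasures, $y$ ranges over the words obtained from $C(x)$ by replacing at most a $p$-fraction of the symbols with $\bot$.
\end{definition}

We call $a$ the \emph{advice}. It may depend on $x$, on $y$ and on the coins of the decoder.

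\begin{claim}\label{claim:count}
If $\delta=1/10$, $L\le 2^{N/100}$ and $N$ is large, then $C$ takes at least $2^{N/2}$ values.
\end{claim}
\begin{proof}
Some family of trees succeeds on the uncorrupted encodings of two thirds of the messages. Each codeword accounts for at most $L$ balls of radius $N/10$, and such a ball has at most $2^{0.47N}$ points.
\end{proof}

\subsection{Expanders}

A Markov operator $A$ that preserves the underlying measure is \emph{$\lambda$-mixing} if its norm on functions of mean zero is at most $\lambda$. Then $A^*$ is $\lambda$-mixing and $A^k$ is $\lambda^k$-mixing. Splitting off the mean gives
\begin{equation}\label{eq:l2}
\norm{Af}^2\le(\E f)^2+\lambda^2\norm f^2 .
\end{equation}
If $f$ takes values in $[0,1]$, then Chebyshev's inequality and the same splitting give
\begin{equation}\label{eq:sample}
\Pr\big[|Af-\E f|\ge\alpha\big]\le\lambda^2/\alpha^2,
\qquad
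\norm{\sqrt f\,A\,\sqrt f}\le \E f+\lambda .
\end{equation}
In the second inequality $\sqrt f$ acts by multiplication.

\subsection{Cayley high dimensional expanders}

\begin{theorem}[\cite{LSV,DK}]\label{thm:lsv}
For every $\lambda>0$ there is an explicit infinite family of finite groups $G$, with subsets $\Gamma\subseteq G$ of bounded size and a random pair $(s,t)\in\Gamma^2$, such that:
\begin{enumerate}
\item The pairs $(s,t)$, $(t,s)$ and $(s^{-1},s^{-1}t)$ have the same distribution. We write $\nu$ for the law of $s$, and $\nu_s$ for the law of $t$ given $s$.
\item The operator $f\mapsto\E_{t\sim\nu_s}f(t)$ on $(\Gamma,\nu)$ is $\lambda$-mixing.
\item The walks $g\mapsto gs$ and $g\mapsto s^{-1}g$, with $s\sim\nu$, are $\lambda$-mixing on $G$.
\end{enumerate}
\end{theorem}

Here $G$ is the vertex set of one of the Cayley complexes of Lubotzky, Samuels and Vishne, with the dimension and the field size large in terms of $\lambda$. The triple $(1,s,t)$ consists of three distinct random vertices of a random top face, translated so that the first is the identity. Items 2 and 3 are the two-sided expansion of the vertex links and of the underlying graph, observed for low-dimensional skeleta by Dinur and Kaufman. The two walks in item 3 are conjugate under $g\mapsto g^{-1}$.

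\section{The Code and its Local List-Decoding Algorithm}\label{sec:code}

\begin{theorem}\label{thm:upper}
For all $\eps,\delta>0$ there are constants $t,L$ and an explicit infinite family of $t$-local binary linear codes of constant rate that are $\delta$-approximately decodable
\begin{itemize}
\item from a $(1/2-\eps)$-fraction of errors by an $(O(\log N\log\log N),L)$ decoder, and
\item from a $(1-\eps)$-fraction of erasures by an $(O(\log N),L)$ decoder.
\end{itemize}
The underlying ABNNR encoding is $\delta$-approximately decodable from a $(1-\eps)$-fraction of errors by an $(O(\log N\log\log N),L)$ decoder. All the decoders run in polynomial time.
\end{theorem}

We first choose $\eta\le1/20$ small in terms of $\delta$, and then $\lambda$ small in terms of $\eps$ and $\eta$.

\subsection{The encoding}

Take $G$ and $\Gamma$ from Theorem~\ref{thm:lsv}, and let $N=|G|$. The \emph{view} of a message $x\in\bits^G$ at $g\in G$ is the function
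\[ x_g:\Gamma^2\to\bits,\qquad x_g(a,b)=x(a^{-1}gb). \]
Distances between views are measured under $\nu\times\nu$.

Fix an auxiliary regular $\lambda$-mixing graph of constant degree on the set $G$. The ABNNR encoding has one symbol for each $h\in G$, consisting of the views $x_g$ at all neighbors $g$ of $h$. This is a tuple of $t$ message bits for a constant $t$. The binary code replaces each symbol by its Hadamard encoding, which we call a \emph{block}.

\subsection{Local lists}

For errors, the \emph{candidates} of a block are the symbols whose encoding agrees with it on at least a $(1/2+\eps/2)$-fraction of positions. By Parseval's identity there are at most $1/\eps^2$ of them. The true symbol is a candidate in at least an $\eps$-fraction of the blocks. For the ABNNR encoding, the received symbol is the only candidate. Let $L_g$ consist of the views at $g$ that are proposed by candidates of at least an $\eps/2$-fraction of the neighbors of $g$.

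For erasures, at least an $\eps/2$-fraction of the blocks have at least an $\eps/2$-fraction of their bits intact. The intact positions of such a block span a subspace of density at least $\eps/2$, so at most $2/\eps$ symbols are consistent with it. Let $L_g$ be the set of views they propose, for the first such neighbor of $g$. Let $L_g$ be empty if there is no such neighbor.

In all cases $|L_g|\le\ell:=2/\eps^3$, and $L_g$ is computed with $O(1)$ queries. By~\eqref{eq:sample}, $x_g\in L_g$ for all but a $4\lambda^2/\eps^2$-fraction of $g$. For erasures, every nonempty list contains $x_g$.

\subsection{Labels and moves}

Fix a radius $r$. A vertex $g$ is \emph{clean} if $L_g$ is nonempty and no two of its elements are at a distance in $(r,5r]$. Being at distance at most $r$ is then an equivalence relation on $L_g$. Its classes are the \emph{labels} at $g$. If $x_g\in L_g$, its class is the \emph{true label}.

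Each $s\in\Gamma$ defines a \emph{right move} $g\mapsto gs$ and a \emph{left move} $g\mapsto s^{-1}g$. A \emph{word} $w$ is a sequence of moves, $g\cdot w$ is the result of applying them in order, and $w^{-1}$ is the word that undoes $w$. Left moves commute with right moves.

The views at the two ends of a right move overlap, since
\[ x_g(a,b)=x_{gs}(a,s^{-1}b). \]
If $b\sim\nu_s$ then $s^{-1}b\sim\nu_{s^{-1}}$. We can therefore compare views at $g$ and views at $gs$ on the overlap, using the measure $\nu\times\nu_s$ at $g$ and the measure $\nu\times\nu_{s^{-1}}$ at $gs$. Left moves are treated in the same way, with $a$ in place of $b$.

A move is \emph{open} at $g$ if both of its endpoints are clean and, within each of their two lists, every pairwise distance changes by at most $r$ when measured on the overlap. An open move maps a label to a label as follows. Take a representative $\sigma$, and return the class of a view $\sigma'$ in the other list that is within $2r$ of $\sigma$ on the overlap. If there is none, or if the move is not open, return a dummy label. A move is \emph{faithful} at $g$ if it is open and both endpoints have a true label.

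\begin{claim}
A faithful move maps the true label to the true label.
\end{claim}
\begin{proof}
Let $g'$ be the other endpoint. Since $\dist(\sigma,x_g)\le r$, the view $\sigma$ is within $2r$ of $x_g$ on the overlap, where $x_g$ and $x_{g'}$ coincide. So a suitable $\sigma'$ exists. Any such $\sigma'$ is within $4r$ of $x_{g'}$ on the overlap, hence within $5r$ overall. As $g'$ is clean, it is within $r$.
\end{proof}

Testing and applying a move costs $O(1)$ queries, and we call this a \emph{probe}. For erasures every open move is faithful.

\begin{claim}\label{claim:allowed}
There is a radius $r\le\eta$, from a fixed finite set, and on each side a set of \emph{allowed} moves, closed under inverses, such that:
\begin{itemize}
\item every allowed move is faithful at all but an $\eta$-fraction of the vertices;
\item on each side, the walk given by $\nu$ conditioned on the allowed moves is $\eta$-mixing.
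\end{itemize}
\end{claim}
\begin{proof}
Consider $r=\eta 5^{-j}$ for $1\le j\le\lceil\ell^2/\eta^3\rceil$. The intervals $(r,5r]$ are disjoint and each list has at most $\ell^2$ distances. So for some $j$, at most an $\eta^3$-fraction of the lists have a distance in $(r,5r]$. Fix this $r$.

For two fixed views, item 2 of Theorem~\ref{thm:lsv} and~\eqref{eq:sample} show that a random overlap changes their distance by more than $r$ with probability at most $\lambda^2/r^2$. Hence a random move at a random vertex is unfaithful with probability at most
\[ 2\big(4\lambda^2/\eps^2+\eta^3+\ell^2\lambda^2/r^2\big)\le3\eta^3 . \]
Discard each move that is unfaithful at more than an $\eta$-fraction of the vertices, together with its inverse. This removes mass at most $6\eta^2$ on each side. The remaining walk has norm at most $(\lambda+6\eta^2)/(1-6\eta^2)\le\eta$ on functions of mean zero.
\end{proof}

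From now on all moves are allowed ones, and random moves are drawn from these conditional distributions. We write $A_L$ and $A_R$ for the two walk operators. Since $\eta<1/2$, every group element is a product of $\lceil\log N\rceil$ allowed right moves.

\subsection{The algorithm}

The next lemma is proved in Sections~\ref{sec:errors} and~\ref{sec:erasures}.

\begin{lemma}\label{lem:transport}
For every $\delta'>0$ the following holds if $\eta$ is small enough and $N$ is large. Let $S$ be a right word of length $\lceil\log N\rceil$, and let $g$ be uniform. Given the true label at $g$ (if it exists), one can find the true label at $g\cdot S$ with probability at least $1-\delta'$, using $O(\log N\log\log N)$ probes. If every open move is faithful, $O(\log N)$ probes suffice.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
The decoder chooses a uniform anchor $g$. The advice consists of $r$, the allowed moves and the true label at $g$, so it takes a bounded number of values.

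To decode the coordinate $i\in G$, draw $a,b\sim\nu$ and put $u=aib^{-1}$. Find a right word $S$ for $g^{-1}u$, and apply Lemma~\ref{lem:transport} to get a label at $u$. Output $\sigma(a,b)$ for a representative $\sigma$ of this label.

If $i$ is uniform, then $g$, $g^{-1}u$ and $(a,b)$ are independent. The label is therefore true with probability at least $1-\delta'$. Given this, $\sigma(a,b)$ differs from $x_u(a,b)=x(i)$ with probability at most $r$. The expected fraction of wrong coordinates is at most $\delta'+\eta\le\delta/3$, and Markov's inequality completes the proof.
\end{proof}

\section{Carrying a Label through Errors}\label{sec:errors}

In this section we prove the first part of Lemma~\ref{lem:transport}. Fix $\beta\le\min\{10^{-6},\delta'/100\}$ and assume $\eta\le\beta/50$.

\subsection{Short words}

We start with a procedure that has polynomial cost. It will only be used on very short words.

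\begin{lemma}\label{lem:short}
Let $W$ be a word of length $n\ge1$, all of whose moves are on one side. There is a procedure with $O(n^3)$ probes that maps the true label at $g$ to the true label at $g\cdot W$, except with probability $e(g,W)$, where $\E_g e(g,W)\le\beta$. We set $e(g,W)=1$ if $g$ has no true label.
\end{lemma}
\begin{proof}
For $n=1$ apply the move. Otherwise cut $W$ into two halves, and treat each half $U$ as follows. Draw a random move $s$ on the other side. Apply $s$, then $U$ recursively, and then $s^{-1}$. Do this three times independently and take the majority.

One trial fails with probability $p(g)\le b(g)+(Ae(\cdot,U))(g)$. Here $A$ is the walk on the other side, and $b(g)$ is the probability that $s$ or $s^{-1}$ is unfaithful where it is used, so $\E b\le2\eta$. The majority fails with probability at most $3p(g)^2$. By~\eqref{eq:l2},
\[ 3\E p^2\le12\eta+6(\beta^2+\eta^2\beta)\le\beta/2 . \]
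The two halves together fail with probability at most $\beta$. The cost satisfies $c(2n)\le6c(n)+12$.
\end{proof}

\subsection{Guides}

A single vertex is unusable with constant probability. To be more reliable than that, we store the label in a form that is spread over a neighborhood.

\begin{definition}
A \emph{guide of radius $\rho$ at $g$} is a randomized procedure that, given a left word $w$ of length $\rho$, outputs a label at $g\cdot w$. Its \emph{accuracy} is the probability, over a random $w$ and its own coins, that this is the true label. It is \emph{valid} if its accuracy is at least $0.9$, and \emph{sharp} if it is at least $0.99$.
\end{definition}

\begin{lemma}[Transfer]\label{lem:transfer}
Let $\rho_1,\rho_2\ge1$ and $n=\max\{\rho_1,\rho_2\}$. Let $W_L$ be a left word and $W_R$ a right word, each of length at most $n$. Using $O(n)$ evaluations of a guide of radius $\rho_1$ at $g$, one can build a guide of radius $\rho_2$ at $g\cdot W_LW_R$ that makes $O(n^4)$ probes per evaluation.

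Moreover, there are sets $B_1,B_2,B_3\subseteq G$ of densities at most $16^{-\rho_1}$, $16^{-\rho_2}$ and $16^{-n}$, of which $B_1$ and $B_2$ do not depend on $W_L$, with the following property. If the old guide is valid, $g\notin B_1\cup B_3$ and $g\cdot W_L\notin B_2$, then the new guide is sharp except with probability $16^{-n}$.
\end{lemma}
\begin{proof}
For left words $w,w'$ of lengths $\rho_1,\rho_2$, we \emph{link} $g\cdot w$ to $g\cdot W_LW_Rw'$ as follows. Draw a random right word $v$ of length $n$, and apply Lemma~\ref{lem:short} in turn to
\[ v,\qquad w^{-1}W_Lw',\qquad v^{-1}W_R . \]
Define
\[ f_1(h)=\E_v e(h,v),\quad f_2(h)=\E_v e(h\cdot v,v^{-1}W_R),\quad f_3(h)=\E_{w,w'}e(h\cdot w,w^{-1}W_Lw'). \]
Each has mean at most $\beta$. For random $w,w'$, the link fails with probability at most
\[ (A_L^{\rho_1}f_1)(g)+(A_L^{\rho_2}f_2)(g\cdot W_L)+(A_R^nf_3)(g). \]
Let $B_1,B_2,B_3$ be the sets on which $A_L^{\rho_1}f_1$, $A_L^{\rho_2}f_2$ and $A_R^nf_3$ exceed $2\beta$. Their densities are as claimed by~\eqref{eq:sample}.

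To build the new guide, evaluate the old one on $k=O(n)$ independent random words $w_1,\dots,w_k$ and store the answers. On input $w'$, the new guide links each $w_j$ to $w'$ and outputs the most frequent label.

Under the hypotheses, a random link fails with probability at most $6\beta$. Call $w_j$ \emph{useful} if its stored label is true and its link to a random $w'$ fails with probability at most $\sqrt{6\beta}$. Each $w_j$ is useful with probability at least $0.9-\sqrt{6\beta}\ge0.89$. By a Chernoff bound, at least $3k/4$ of them are useful, except with probability $16^{-n}$. In that case the new guide errs only if at least $k/4$ useful links fail. This has probability at most $4\sqrt{6\beta}\le0.01$.
\end{proof}

In every transfer below the larger radius is at most the square of the smaller one. So every guide of radius $\rho$ that we meet costs $O(\rho^8)$ probes per evaluation, and we only consider such guides.

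We can also \emph{compare} two guides of radius $\rho$ at the same vertex. Evaluate both on $O(\rho)$ random words, and pass if they disagree on at most $5\%$ of them. Except with probability $16^{-\rho}$, two sharp guides pass, and a sharp guide and an invalid one do not.

\subsection{Long words}

\begin{lemma}\label{lem:carry}
For every large enough $\rho$ there is a procedure $\Carry_\rho$ that receives a guide of radius $\rho$ at $g$ and a right word $S$ of length at most $\rho^{10}$, and returns a guide of radius $\rho$ at $g\cdot S$. It always makes $O(\rho^{14})$ probes.

Let $\mathrm{err}_\rho(g,S)$ be the probability that the output is invalid, and $\mathrm{cost}_\rho(g,S)$ the expected number of probes, each maximized over valid input guides. Then
\[ \E_g\mathrm{err}_\rho(g,S)\le2^{-\rho},\qquad \E_g\mathrm{cost}_\rho(g,S)=O(\rho^{11}). \]
\end{lemma}

Let $\rho_*$ be a large constant. For $\sqrt{\rho_*}\le\rho\le\rho_*$, transfer the guide along $S$ one move at a time. The cost is bounded and the mean error is at most $4\rho^{10}16^{-\rho}\le2^{-\rho}$. For larger $\rho$ we recurse.

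\begin{algorithm}[$\Carry_\rho$ for $\rho>\rho_*$]
Let $\sigma=\lceil\sqrt\rho\rceil$ and $K=\sigma+\lceil13\log\sigma\rceil$. Cut $S$ into at most $\lceil\rho^{10}/\sigma^{10}\rceil\le\sigma^{10}$ pieces of length at most $\sigma^{10}$. Repeat the following round at most $2\sigma$ times.
\begin{enumerate}
\item Run $K$ independent \emph{copies}. A copy draws a random left word $w$ of length $\rho$, and transfers the input guide to a guide of radius $\sigma$ at $g\cdot w$. It applies $\Carry_\sigma$ to the pieces of $S$ in order. It then transfers the result along $w^{-1}$ to a guide of radius $\rho$ at $g\cdot S$.
\item Compare the guide of the first copy with each of the others. If all comparisons pass, return it.
\end{enumerate}
If no round passes, return any of the guides.
\end{algorithm}

\begin{proof}[Proof of Lemma~\ref{lem:carry}]
We argue by induction on $\rho$. Fix a valid input guide. A copy is \emph{good} if both of its transfers return sharp guides and all its calls to $\Carry_\sigma$ return valid ones.

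\paragraph{One copy.}
Given $w$, a copy fails to be good with probability at most $F(g\cdot w)+F'(g,w)$, for functions $F$ and $F'$ defined as follows.

The function $F$ is the sum, truncated at $1$, of the errors of the recursive calls, the indicator of $B_2$ in the first transfer and the indicator of $B_1$ in the second. These depend on $g$ and $w$ only through $g\cdot w$, and
\[ \E F\le(\sigma^{10}+2)2^{-\sigma}. \]
The function $F'$ collects the other four exceptional sets and the two sampling errors of the transfers. So $\E_gF'(g,w)\le6\cdot16^{-\rho}$ for every $w$.

Thus a copy is good except with probability $p(g)=(A_L^\rho F)(g)+\E_wF'(g,w)$. Call $g$ \emph{typical} if $p(g)\le\sigma^{11}2^{-\sigma}$. Otherwise $(A_L^\rho F)(g)$ exceeds its mean by $2^{-\sigma}$, or $\E_wF'(g,w)>2^{-\sigma}$. By~\eqref{eq:sample} and Markov's inequality, the density of atypical vertices is at most
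\[ 16^{-\rho}4^\sigma+6\cdot16^{-\rho}2^\sigma\le4^{-\rho}. \]

\paragraph{Error.}
Let $g$ be typical. A round can return an invalid guide only if a comparison misbehaves or no copy is good. The latter has probability at most
\[ p(g)^K\le2^{-(\sigma-11\log\sigma)(\sigma+13\log\sigma)}\le2^{-\sigma^2-\sigma}. \]
A round fails to pass with probability at most $Kp(g)+K16^{-\rho}\le2^{-3\sigma/4}$, and the rounds are independent. Since $\sigma^2\ge\rho$,
\[ \E_g\mathrm{err}_\rho(g,S)\le4^{-\rho}+2\sigma\big(2^{-\rho-\sigma}+K16^{-\rho}\big)+2^{-3\rho/2}\le2^{-\rho}. \]

\paragraph{Cost.}
The transfers and comparisons of a round make $O(\rho^{10})$ probes. The worst-case cost $P$ therefore satisfies $P(\rho)\le4\sigma^{12}P(\sigma)+O(\sigma\rho^{10})$, which gives $P(\rho)=O(\rho^{14})$.

Let $Q(\rho)=\max_S\E_g\mathrm{cost}_\rho(g,S)$. For uniform $g$, every recursive call in the first round is made at a uniform vertex. With probability $1-O(2^{-\sigma/2})$ all these calls receive valid guides and there is no second round. Charging the worst-case cost otherwise,
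\[ Q(\rho)\le K\lceil\rho^{10}/\sigma^{10}\rceil\,Q(\sigma)+O(\rho^{10})+O(2^{-\sigma/2}\rho^{14}). \]
Since $K\sigma=(1+O(\log\sigma/\sigma))\rho$, this gives
\[ \frac{Q(\rho)}{\rho^{11}}\le\Big(1+O\Big(\frac{\log\sigma}{\sigma}\Big)\Big)\frac{Q(\sigma)}{\sigma^{11}}+O\Big(\frac1\sigma\Big). \]
The radii in the recursion grow doubly exponentially, so the sum of $\log\sigma/\sigma$ over them is bounded. Hence $Q(\rho)=O(\rho^{11})$.
\end{proof}

\begin{proof}[Proof of the first part of Lemma~\ref{lem:transport}]
Let $\rho=\lceil2\log\log N\rceil$. Lemma~\ref{lem:short} turns the true label at $g$ into a guide of radius $\rho$, which is valid for all but a $10\beta$-fraction of $g$. Cut $S$ into $O(\log N/\rho^{10})$ pieces and apply $\Carry_\rho$ to them in order. The total added error is $o(1)$. When the first guide is valid, the expected cost is $O(\rho\log N)$. This includes the calls made after a failure, since a failure has probability $O(1/\log N)$ and the worst-case cost is $O(\rho^4\log N)$.

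At $u=g\cdot S$, evaluate the guide on a random $w$ and apply Lemma~\ref{lem:short} to $w^{-1}$. For all but a $10\beta$-fraction of $u$, a valid guide yields the true label with probability at least $0.8$. The majority of a constant number of trials is then correct except with probability $\delta'/4$. Finally, stop the whole procedure when it exceeds a large constant times $\rho\log N$ probes. By Markov's inequality this adds at most $\delta'/4$ to the error.
\end{proof}

\section{Routing around Erasures}\label{sec:erasures}

We now prove the second part of Lemma~\ref{lem:transport}. It suffices to find a path of open moves from $g$ to $u=g\cdot S$. Set
\[ \tau=28\eta,\qquad\theta=2(\sqrt{2\tau}+\eta), \]
and assume $\theta\le2^{-14}$.

\subsection{Searching along a plan}

A \emph{plan} is a sequence of $n$ steps. Step $j$ consists of a side and a word $f_j$ of at most six moves. To take the step, we draw a random move $s$ on that side and apply $sf_j$. The step is open if all of these moves are open where they are used. The operator $(A_j\phi)(v)=\E_s\phi(v\cdot sf_j)$ is $\eta$-mixing.

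\begin{algorithm}[$\Search(v,j)$]
If $j=n$, succeed. Otherwise make up to two independent tries. In each, take step $j+1$ from $v$, and if it is open call $\Search(v',j+1)$ at the vertex $v'$ reached. Succeed, and return the path, as soon as one of these calls succeeds.
\end{algorithm}

Let $\phi_j(v)$ be the probability that $\Search(v,j)$ fails.

\begin{claim}\label{claim:fail}
$\E\phi_j\le\tau$ for every $j$.
\end{claim}
\begin{proof}
We have $\phi_n=0$ and $\phi_{j-1}\le(b_j+A_j\phi_j)^2$, where $b_j(v)$ is the probability that step $j$ from $v$ is not open. Since $\E b_j\le7\eta$, \eqref{eq:l2} and induction give $\E\phi_{j-1}\le14\eta+2(\tau^2+\eta^2\tau)\le\tau$.
\end{proof}

Consider an experiment in which some searches are run, with plans that agree after step $j_0$. Mark some calls at depth $j_0$, by a rule that depends only on what happened before the call, and mark all their descendants. Let $m_j(v)$ be $N$ times the expected number of marked calls to $\Search(v,j)$. Let $\pi$ be the expected number of successful marked calls at depth $j_0$.

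\begin{claim}\label{claim:density}
For $j>j_0$ we have $m_j\le2A_j^*m_{j-1}$ and $\norm{m_j}\le4\pi+\theta^{j-j_0}\norm{m_{j_0}}$.
\end{claim}
\begin{proof}
The first inequality holds because a call makes at most two tries, each with a fresh random move.

A successful call has exactly one successful child, unless it is at depth $n$, and a failed call has none. So $\langle m_j,1-\phi_j\rangle=\pi$ at every depth. By Claim~\ref{claim:fail}, $\E m_j\le\pi+\sqrt\tau\norm{m_j}$. Therefore
\[ \norm{m_j}\le2\E m_{j-1}+2\eta\norm{m_{j-1}}\le2\pi+\theta\norm{m_{j-1}}, \]
and we iterate.
\end{proof}

From a uniform start $m_0=1$, so the expected number of calls is at most $5(n+1)$. An \emph{attempt} is a search that is abandoned after $5(n+1)/\tau$ calls. It makes $O(n)$ probes. If $\psi(v)$ is the probability that an attempt from $v$ does not succeed, then
\begin{equation}\label{eq:attempt}
\E\psi\le2\tau\qquad\text{for every fixed plan.}
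\end{equation}

\subsection{Undoing the detours}

Let $n_0$ be the least power of two with $n_0\ge\log N$. Put $n_i=n_0/2^i$, ending with $n_I=2$. The sides $e_0,e_1,\dots$ alternate, and $e_0$ is the left side.

Phase $i$ has a prescribed word of length at most $6n_i$, on side $e_{i+1}$. Its plan has $2n_i$ steps. The first $n_i$ steps have side $e_i$, and their words $f_j$ spell out the prescribed word. The last $n_i$ steps have side $e_{i+1}$ and empty words. We call these the \emph{free} steps.

\begin{algorithm}[Routing]\mbox{}
\begin{itemize}
\item Phase $0$ makes $T_0=1$ attempt, from $g$, with prescribed word $S$. After $n_0$ steps its path is at $u\cdot d_0$, where $d_0$ consists of the random left moves.
\item The free steps of phase $i-1$ visit vertices $u\cdot d_{i-1}c$, with $c$ a word on side $e_i$. Phase $i$ makes attempts from the last $T_i=\min\{i,n_i\}$ of these vertices until one succeeds. Its prescribed word is $d_{i-1}^{-1}$. After $n_i$ steps its path is at $u\cdot d_i$, where $d_i$ is $c$ followed by the $n_i$ new random moves.
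\item After phase $I$, follow $d_I^{-1}$ from $u\cdot d_I$ to $u$.
\end{itemize}
\end{algorithm}

The word $d_i$ has length at most $3n_i=6n_{i+1}$, so it fits the next plan. The number of probes is $O(\sum_i(i+1)n_i)=O(\log N)$.

It remains to bound the probability of failure. The plan of a phase is correlated with its starting vertices, so~\eqref{eq:attempt} does not apply directly. The free steps remove this correlation.

\begin{claim}\label{claim:phase}
The probability that phase $i+1$ is reached and fails is at most $5T_i\theta^{T_{i+1}}$.
\end{claim}
\begin{proof}
For the analysis, run abandoned searches to completion and ignore their results. For a word $d$, mark the calls of phase $i$ at depth $n_i$ for which the word playing the role of $d_i$ equals $d$. Let $m_j^d$ and $\pi_d$ be as in Claim~\ref{claim:density}. Then $\sum_d\pi_d\le T_i$.

Write $\Pr[d]$ for the probability that a random word on side $e_i$, of the same length as $d$, equals $d$. Split $d=cd'$, where $d'$ has length $n_i$, and condition on $u$. Each call makes at most two tries. So the free steps of the previous phase begin with $c$ with probability at most $T_{i-1}2^{2n_{i-1}}\Pr[c]$. Given this, the expected number of marked calls at depth $n_i$ is at most $2^{n_i}\Pr[d']$. For $i=0$ only the second factor is present. All these calls are at $u\cdot d$, and $u$ is uniform. Hence
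\begin{equation}\label{eq:flat}
\max_v m^d_{n_i}(v)\le2^{6n_i}\Pr[d],\qquad\sum_d\max_v m^d_{n_i}(v)\le2^{7n_i},
\end{equation}
where the second bound uses that $d$ has at most $n_i$ possible lengths.

Let $T=T_{i+1}\le n_i/2$, and let $j=2n_i-T+1$ be the depth of the first of the last $T$ vertices. By Claim~\ref{claim:density},
\[ \sum_d\norm{m_j^d}\le4T_i+\theta^{n_i/2}2^{7n_i}\le5T_i . \]
The plan of phase $i+1$ depends only on $d$. Let $\psi_d$ be its failure function, and let $A$ be the operator of a free step. Given the path of phase $i$, all attempts fail with probability equal to the product of $\psi_d$ over its last $T$ vertices. Sum this product over all chains of marked calls from depth $j$ to depth $2n_i$. By~\eqref{eq:sample} and~\eqref{eq:attempt}, the expectation is at most
\[ 2^{T-1}\Big\langle\sqrt{\psi_d}\,m_j^d,\ \big(\sqrt{\psi_d}\,A\sqrt{\psi_d}\big)^{T-1}\sqrt{\psi_d}\Big\rangle\le\theta^T\norm{m_j^d}. \]
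Summing over $d$ proves the claim.
\end{proof}

We have $T_i\le2T_{i+1}$, and each integer occurs at most twice among $T_1,\dots,T_I$. So the bounds of Claim~\ref{claim:phase} sum to $O(\theta)$. Phase $0$ fails with probability at most $2\tau$. The last walk has at most six moves, so by~\eqref{eq:flat} it fails to be open with probability at most $2^{14}\cdot6\eta$. The total is below $\delta'$ for small $\eta$. This completes the proof of Lemma~\ref{lem:transport}.

\section{A Lower Bound for Local Encodings}\label{sec:local}

In the last two sections bits are written as $\pm1$, and $\eta$ denotes a new constant. For two messages $x,x'$ put $d_i=(x_i-x'_i)/2$. Both lower bounds use the following observation. If $\dist(x,x')\ge0.3$ and $\dist(z,x)\le0.1$, then
\begin{equation}\label{eq:adv}
\E_i d_iz_i=\dist(z,x')-\dist(z,x)\ge0.1 .
\end{equation}
We will also use that two conditionally independent, identically distributed binary strings have expected agreement at least $1/2$. It follows that for $0<\alpha\le1/2$,
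\begin{equation}\label{eq:agree}
\Pr[\text{their agreement is at least }1/2-\alpha]\ge\alpha .
\end{equation}

\begin{theorem}\label{thm:local}
Fix $t$, $R>0$ and $\eta\in(0,1/4)$. Let $C:\{\pm1\}^N\to\Sigma^M$ be $t$-local with $N/M\ge R$. Suppose a $(q,L)$ decoder with $L\le2^{\sqrt{\log N}}$ decodes $C$ $\frac1{10}$-approximately from a $(1/2+\eta)$-fraction of errors, or from a $(1/4+\eta)$-fraction if $|\Sigma|=2$. Then $q=\Omega(\log N\log\log N)$.
\end{theorem}
\begin{proof}
Let $U$ be the set of message bits on which at most $100t/R$ symbols depend, so $|U|\ge0.99N$. Choose $x$ uniformly, and obtain $x'$ by resampling the bits in $U$. Let $V=\{i:x_i\ne x'_i\}$. Choose the symbols $y_j$ independently as follows. With probability $1-\eta/2$, take $C(x)_j$ or $C(x')_j$ by a fair coin. Otherwise take $C(z)_j$, where $z$ is obtained from $x$ by resampling the bits in $V$.

By Claim~\ref{claim:count}, $Mt\ge N/2$. So with high probability
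\[ \dist(y,C(x))\le\tfrac12\dist(C(x),C(x'))+\eta/2+o(1)\qquad\text{and}\qquad\dist(x,x')\ge0.3 . \]
Using~\eqref{eq:agree} with $\alpha=\eta/2$ in the binary case, $y$ is within the decoding radius with probability at least $\eta/2-o(1)$. By~\eqref{eq:adv}, we can fix a family of trees and an advice $a$ such that
\begin{equation}\label{eq:pairs}
\E_{i,i'}\E\big[d_id_{i'}T_{a,i}(y)T_{a,i'}(y)\big]=\E\Big[\big(\E_id_iT_{a,i}(y)\big)^2\Big]\ge\frac{\eta}{400L}.
\end{equation}

Condition on $V$ and on $x$ outside $V$. The signs $d_i=x_i$ for $i\in V$ remain uniform, and $d_i=0$ elsewhere. Join two elements of $V$ if some symbol depends on both. This graph has bounded degree, so for some $D=\Omega(\log N)$ every ball of radius $D$ has at most $\sqrt N$ vertices.

Let $i,i'\in V$ be at distance more than $D$. Put $v\in V$ in layer $k(v)$, the minimum of $D$ and its distance from $i$. Write $x_v=\xi_vs_{k(v)}$ with independent uniform signs $\xi_v$ and $s_0,\dots,s_D$, and condition on $\xi$. The signs $z_k=s_{k-1}s_k$ are independent and uniform, and $d_id_{i'}=\xi_i\xi_{i'}z_1\cdots z_D$.

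The inputs of a symbol that lie in $V$ are in at most two consecutive layers, and the law of $y_j$ does not change when all of them are flipped. So this law depends on at most one $z_k$. Each possible value of $y_j$ has probability at least $1/\Lambda$, where $\Lambda=2^{t+1}/\eta$.

Run both trees, and let $n_k$ be the number of symbols read that depend on $z_k$. Then $\sum_kn_k\le2q$. Given the answers the $z_k$ are still independent, and the odds of $z_k$ lie between $\Lambda^{-n_k}$ and $\Lambda^{n_k}$. The conditional expectation of $z_1\cdots z_D$ is therefore at most
\[ \prod_k\big(1-\Lambda^{-n_k}\big)\le\exp\big(-D\Lambda^{-2q/D}\big) \]
in absolute value, by convexity. With~\eqref{eq:pairs} this gives
\[ \frac{\eta}{400L}\le N^{-1/2}+\exp\big(-D\Lambda^{-2q/D}\big). \]
Hence $D\Lambda^{-2q/D}=O(\sqrt D)$, that is, $q=\Omega(D\log D)$.
\end{proof}

\section{A Lower Bound for Arbitrary Encodings}\label{sec:general}

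\begin{theorem}\label{thm:general}
For every $\eta\in(0,1/4)$ there is $c>0$ such that the following holds for large $N$. Let $C:\{\pm1\}^N\to\Sigma^M$ be any function and let $R=N/M$. Suppose a $(q,L)$ decoder with $L\le2^{N^{1-\eta}}$ decodes $C$ $\frac1{10}$-approximately.
\begin{enumerate}
\item If it decodes from a $1/2$-fraction of errors, then $q\ge c\log N/\log(100|\Sigma|^2/R)$.
\item If $|\Sigma|=2$ and it decodes from a $(1/2+\eta)$-fraction of erasures, then $q\ge c\log N/\log(200/R)$.
\item If $|\Sigma|=2$ and it decodes from a $(1/2-\eps)$-fraction of errors, where $\eps\le1/4-\eta$ and $\eps R\ge N^{-c}$, then
\[ q\ge\frac{c\log N}{\eps^2\log(1/(\eps R))}. \]
\end{enumerate}
\end{theorem}

\subsection{A pair of messages that cannot be told apart}

Let $f:\{\pm1\}^N\to\{\pm1\}^K$ be any function. An \emph{agreement test of size $\ell$} is a function of the form
\[ \kappa(x,x')=\one[f(x)_J=f(x')_J]\cdot h(f(x)_J), \]
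where $J\subseteq[K]$, $|J|\le\ell$ and $|h|\le1$. The \emph{weight} of a linear combination is the sum of the absolute values of its coefficients.

\begin{lemma}\label{lem:pair}
Let $N$ be large and $K\ge N/2$. There is a random pair $(x,x')$ of conditionally independent, identically distributed messages such that:
\begin{enumerate}
\item $\dist(x,x')\ge0.3$ with probability $1-o(1)$.
\item Let $A$ be computed from $(x,x')$ and independent coins, and take at most $L\ge2$ values. Let each $G_{a,i}$ be a linear combination of agreement tests of size $\ell$, of weight at most $W$. Then
\[ \Big|\E\,\E_i\,d_iG_{A,i}(x,x')\Big|\le7\,W\Big(\frac{50K}{N}\Big)^{\ell}\Big(\frac{\log L}{N}\Big)^{1/4}. \]
\end{enumerate}
\end{lemma}
\begin{proof}
Let $S\subseteq[K]$ contain each element independently with probability $p=N/(50K)$. Let $t$ be uniform in $\{0,\dots,t_0-1\}$, where $t_0=\lfloor N/50\rfloor$, and let $i_1,\dots,i_t$ be independent uniform indices in $[N]$. Choose $x$ uniformly and put
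\[ Z=\big(S,\ f(x)_S,\ t,\ i_1,\dots,i_t,\ x_{i_1},\dots,x_{i_t}\big). \]
Let $x'$ be an independent copy of $x$ given $Z$.

Once $S$ and the indices are fixed, $Z$ partitions the messages into at most $2^{|S|+t}$ classes, and $x'$ is uniform in the class of $x$. A ball of radius $0.3N$ has at most $2^{0.89N}$ points. So $\dist(x,x')<0.3$ has conditional probability at most $2^{|S|+t-0.11N}$. Since $|S|\le N/20$ with probability $1-o(1)$, the first item follows.

For the second item, write $P_a(x,x')=\Pr[A=a\mid x,x']$. For a fixed set $S_0$ define
\[ b_{a,i}(S_0)=\E\Big[\ \big|\E[d_iP_a(x,x')\mid Z]\big|\ \Big|\ S=S_0\Big]. \]
We first show that queries amplify this quantity by a bounded factor, and then that it is small.

\begin{claim}\label{claim:plant}
For every agreement test $\kappa$ of size $\ell$,
\[ \big|\E[d_iP_a(x,x')\kappa(x,x')]\big|\le p^{-\ell}\,\E_Sb_{a,i}(S). \]
\end{claim}
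\begin{proof}
Fix $Z$, with class $X$. Split $X$ into subclasses $X_w$ according to the value $w$ of $f(\cdot)_J$. Then
\[ \E[d_iP_a\kappa\mid Z]=\sum_w\Big(\frac{|X_w|}{|X|}\Big)^2h(w)\E_{x,x'\in X_w}[d_iP_a]. \]
In absolute value this is at most $\sum_w\frac{|X_w|}{|X|}\big|\E_{x,x'\in X_w}[d_iP_a]\big|$. The subclasses are exactly the classes of the sample $S\cup J$, and the function $P_a$ does not depend on the sample. So averaging over $Z$ gives the bound
\[ \E_Sb_{a,i}(S\cup J)=\E_S\big[b_{a,i}(S)\mid J\subseteq S\big]\le p^{-\ell}\,\E_Sb_{a,i}(S).\qedhere \]
\end{proof}

\begin{claim}\label{claim:pin}
$\E_i\sum_a\E_Sb_{a,i}(S)\le7(\log L/N)^{1/4}$.
\end{claim}
\begin{proof}
Let $i$ be uniform and independent of everything else. Let $Y_s$ consist of the first $s$ of a fresh sequence of uniform indices, together with the values of $x$ on them. For every $s$,
\[ I(x_i;A\mid Z,i)\le I(x_i;Y_s\mid Z,i)+I(x_i;A\mid Z,Y_s,i). \]
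Average this over $0\le s<m$. The second term equals $I(Y_{s+1};A\mid Z,Y_s)$, so by the chain rule its average is at most $(\log L)/m$.

For the first term, let $\Phi_k\in[0,1]$ be the entropy of $x_i$ given $i$, $S$, $f(x)_S$ and $k$ random coordinates of $x$. The sequence $\Phi_k$ is nonincreasing, and the first term equals $\E_t[\Phi_t-\Phi_{t+s}]\le m/t_0$. Taking $m=\lceil\sqrt{t_0\log L}\rceil$ we get
\[ I(x_i;A\mid Z,i)\le3\sqrt{\log L/t_0}. \]
The same bound holds for $x'$, because $(Z,x')$ is distributed like $(Z,x)$ and we used nothing about $A$ except its range.

Let $\mu_i=\E[x_i\mid Z]=\E[x'_i\mid Z]$. Given $Z$, the sum $\sum_a|\E[(x_i-\mu_i)\one[A=a]\mid Z]|$ is at most the $\ell_1$ distance between the law of $(x_i,A)$ and the product of its marginals. By Pinsker's inequality and concavity, its average over $Z$ and $i$ is at most $\sqrt{2I(x_i;A\mid Z,i)}$. Since $2d_i=(x_i-\mu_i)-(x'_i-\mu_i)$, the quantity in the claim is at most $\sqrt6\,(\log L/t_0)^{1/4}\le7(\log L/N)^{1/4}$.
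\end{proof}

The left side of the second item is $|\E_i\sum_a\E[d_iP_aG_{a,i}]|$, so the two claims prove it.
\end{proof}

\subsection{Mixtures of two codewords}

We prove the first two items of Theorem~\ref{thm:general}. By Claim~\ref{claim:count}, $M\log|\Sigma|\ge N/2$, so Lemma~\ref{lem:pair} applies to the functions $f$ below.

In each case we build a received word $y$ from the pair $(x,x')$. For a fixed family of trees, let $A$ be the first advice $a$ with $\dist(T_a(y),x)\le0.1$. Set $A=0$ if there is none or if $\dist(x,x')<0.3$, and let $T_{0,i}=0$. Suppose $y$ is an admissible corruption of $C(x)$ with probability at least $\gamma$. By~\eqref{eq:adv} and averaging, some family satisfies
\begin{equation}\label{eq:success}
\E\,\E_i\,d_iT_{A,i}(y)\ge0.1\cdot\tfrac23\,(\gamma-o(1))\ge\gamma/20 .
\end{equation}

\paragraph{Item 1.}
Order $\Sigma$, and let $f$ consist of the $M|\Sigma|$ bits that record whether $C(x)_j\ge z$. Put
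\[ y_j=\min\{C(x)_j,C(x')_j\}. \]
The word $y$ is within distance $1/2$ of at least one of the two codewords, so by symmetry we may take $\gamma=1/2$.

The indicator of $y_j=z$ is the indicator that both symbols are at least $z$, minus the indicator that both exceed $z$. Expanding over the leaves, a tree of depth $q$ is a combination of agreement tests of size $q$ and weight at most $(2|\Sigma|)^q$. Lemma~\ref{lem:pair} and~\eqref{eq:success} give
\[ \frac1{40}\le7\Big(\frac{100|\Sigma|^2}{R}\Big)^q\Big(\frac{\log(L+1)}{N}\Big)^{1/4}. \]
The last factor is $O(N^{-\eta/4})$, and the item follows.

\paragraph{Item 2.}
Let $f=C$, and obtain $y$ from $C(x)$ by erasing the positions where it differs from $C(x')$. By~\eqref{eq:agree} we may take $\gamma=\eta$. The indicators of $y_j=1$ and of $y_j=-1$ are agreement tests, and the indicator of $y_j=\bot$ is $1$ minus an agreement test. So a tree of depth $q$ has weight at most $4^q$, and
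\[ \frac\eta{20}\le7\Big(\frac{200}{R}\Big)^q\Big(\frac{\log(L+1)}{N}\Big)^{1/4}. \]

\subsection{Adding noise}

We turn to item 3. Here $R\le2$, so $\eps\ge N^{-c}/2$ and $N/2\le M\le N^{1+c}$. We may assume $1\le q\le N^{\eta/4}$, since for small $c$ the bound is trivial for larger $q$.

Let $f=C$ and $\theta=\min\{1,16\eps\}$. Put $m_j=(C(x)_j+C(x')_j)/2$. Given $(x,x')$, let $\mathcal P$ be the product distribution on $\{\pm1\}^M$ with means $\theta m_j$, and draw $y\sim\mathcal P$.

By~\eqref{eq:agree}, with probability at least $\eta/2$ the two codewords have agreement at least $1/2-\eta/2$. The expected correlation of $y$ with $C(x)$ is then at least $\theta(1/2-\eta/2)\ge2\eps+\min\{\eta,2\eps\}$. By Chebyshev's inequality the correlation is at least $2\eps$ with probability $1-o(1)$. So~\eqref{eq:success} holds with right side $\eta/40$. Set $\zeta=\eta/400$.

The advice now depends on the noise. We remove this dependence by fixing a few coordinates, a standard technique; see~\cite{CDGS,GSV}.

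\begin{claim}\label{claim:fix}
There is an advice $A^*$, computed from $(x,x')$ and independent coins, that takes at most $2^{N^{1-\eta/2}}$ values, and there are trees $T^*_{a,i}$ of depth at most $q$ with outputs in $[-1,1]$, such that
\[ \E\,\E_i\Big[d_i\E_{y'\sim\mathcal P}T^*_{A^*,i}(y')\Big]\ge\eta/40-3\zeta . \]
\end{claim}
\begin{proof}
Fix $(x,x')$. For each $a\ne0$, let $Y$ be the set of words for which $A=a$. While $\mathcal P(Y)\ge\zeta/L$, choose a partial assignment $y_B=z$ with $|B|$ as large as possible subject to
\[ \mathcal P(y_B=z\mid Y)\ge(1+\zeta/q)^{|B|}\,\mathcal P(y_B=z)>0 . \]
The empty assignment qualifies. Remove the piece $Y'=Y\cap\{y_B=z\}$ from $Y$, and set $A^*=(a,B,z)$ on it. Let $T^*_{A^*,i}$ be $T_{a,i}$ with the values $z$ substituted on $B$. On all remaining words set $A^*=0$, with zero trees. This discards mass at most $\zeta$.

We have $(1+\zeta/q)^{|B|}\le L/\zeta$, so $|B|\le(2q/\zeta)\ln(L/\zeta)$. This gives the bound on the range of $A^*$.

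By maximality, an assignment to at most $q$ coordinates outside $B$ is at most $e^\zeta$ times as likely under $\mathcal P(\cdot\mid Y')$ as under $\mathcal P$. So the leaf reached by $T^*_{A^*,i}$ has the same law under both, up to total variation distance $\zeta$. Its expected output changes by at most $2\zeta$.
\end{proof}

Next we show that the noise reduces the effective number of queries to $O(\theta^2q+1)$. Let $\ell=\lceil6\theta^2q+2\log(1/\zeta)\rceil$.

\begin{claim}\label{claim:degree}
For a tree $T$ of depth at most $q$ with outputs in $[-1,1]$, the expectation $\E_{y\sim\mathcal P}T(y)$ is within $\zeta$ of a combination of agreement tests of size $\ell$ and weight at most $(2/\theta)^\ell$.
\end{claim}
\begin{proof}
Pad $T$ so that each path reads exactly $q$ distinct positions. Let a uniformly random leaf have positions $j_1,\dots,j_q$, answers $w_1,\dots,w_q$ and output $o$. Under the product distribution with means $\xi$, the expectation of $T$ is
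\[ \E\Big[o\prod_{s=1}^q(1+\xi_{j_s}w_s)\Big]=\sum_{k=0}^q\E\big[o\cdot e_k(\xi_{j_1}w_1,\dots,\xi_{j_q}w_q)\big], \]
where $e_k$ is the $k$-th elementary symmetric polynomial.

If $\xi\in\{\pm\theta\}^M$, the products $\xi_{j_s}w_s$ are independent and uniform in $\{\pm\theta\}$. By Cauchy--Schwarz, the terms with $k>\ell$ then contribute at most
\[ \Big(\sum_{k>\ell}\binom qk\theta^{2k}\Big)^{1/2}\le\Big(\sum_{k>\ell}2^{-k}\Big)^{1/2}\le\zeta \]
in absolute value. Their sum is multilinear in $\xi$, so the bound holds on all of $[-\theta,\theta]^M$, and in particular at $\xi=\theta m$.

Each monomial $\prod_{j\in J}m_j$ is an agreement test. The terms with $k\le\ell$ have weight at most
\[ \sum_{k\le\ell}\binom qk\theta^k\le\theta^{-\ell}e^{\theta^2q}\le(2/\theta)^\ell.\qedhere \]
\end{proof}

Combining Claims~\ref{claim:fix} and~\ref{claim:degree} with Lemma~\ref{lem:pair},
\[ \frac\eta{40}-4\zeta\le7\Big(\frac{100}{\theta R}\Big)^\ell N^{-\eta/8}. \]
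Since $\theta\ge\eps$, for large $N$ this gives
\[ \ell\ge\frac{\eta\log N}{10\log(100/(\eps R))}. \]
If $c$ is small enough, the assumption $\eps R\ge N^{-c}$ makes the right side at least $4\log(1/\zeta)+2$. Then $6\theta^2q$ is at least half of it. As $\theta\le16\eps$ and $\eps R\le1/2$, item 3 follows. \qed

\begin{thebibliography}{99}

\bibitem{ABNNR} N.~Alon, J.~Bruck, J.~Naor, M.~Naor and R.~Roth. Construction of asymptotically good low-rate error-correcting codes through pseudo-random graphs. \emph{IEEE Trans. Inform. Theory}, 38(2), 1992.

\bibitem{BMVY} M.~Bafna, D.~Minzer, N.~Vyas and Z.~Yun. Quasi-linear size PCPs with small soundness from HDX. In \emph{Proc. STOC}, 2025.

\bibitem{CDGS} S.~Coretti, Y.~Dodis, S.~Guo and J.~Steinberger. Random oracles and non-uniformity. In \emph{Proc. EUROCRYPT}, 2018.

\bibitem{DHIP} Y.~Dikstein, M.~Hopkins, R.~Impagliazzo and T.~Pitassi. High rate efficient local list decoding from HDX. arXiv:2601.22535, 2026.

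\bibitem{DELLM} I.~Dinur, S.~Evra, R.~Livne, A.~Lubotzky and S.~Mozes. Locally testable codes with constant rate, distance, and locality. In \emph{Proc. STOC}, 2022.

\bibitem{DHKLT} I.~Dinur, P.~Harsha, T.~Kaufman, I.~Livni Navon and A.~Ta-Shma. List decoding with double samplers. In \emph{Proc. SODA}, 2019. arXiv:1808.00425.

\bibitem{DK} I.~Dinur and T.~Kaufman. High dimensional expanders imply agreement expanders. In \emph{Proc. FOCS}, 2017.

\bibitem{FRPU} U.~Feige, P.~Raghavan, D.~Peleg and E.~Upfal. Computing with noisy information. \emph{SIAM J. Comput.}, 23(5), 1994.

\bibitem{For} G.~D. Forney. Exponential error bounds for erasure, list, and decision feedback schemes. \emph{IEEE Trans. Inform. Theory}, 14(2), 1968.

\bibitem{Gin} J.~Ginibre. General formulation of Griffiths' inequalities. \emph{Comm. Math. Phys.}, 16, 1970.

\bibitem{GGS} G.~Goldberg, T.~Gur and S.~Saraogi. Nearly tight lower bounds for relaxed locally decodable codes via robust daisies, arXiv:2511.21659, 2025; and Lower bounds for adaptive relaxed locally decodable codes via the capped Horvitz--Thompson estimator, arXiv:2611.04678, 2026.

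\bibitem{GSV} A.~Grinberg, R.~Shaltiel and E.~Viola. Indistinguishability by adaptive procedures with advice, and lower bounds on hardness amplification proofs. In \emph{Proc. FOCS}, 2018.

\bibitem{GL} T.~Gur and O.~Lachish. A lower bound for relaxed locally decodable codes. arXiv:1904.08112, 2019.

\bibitem{GI} V.~Guruswami and P.~Indyk. Linear time encodable and list decodable codes. In \emph{Proc. STOC}, 2003.

\bibitem{GK} V.~Guruswami and V.~Kabanets. Hardness amplification via space-efficient direct products. \emph{Comput. Complexity}, 17(4), 2008.

\bibitem{IJKW} R.~Impagliazzo, R.~Jaiswal, V.~Kabanets and A.~Wigderson. Uniform direct product theorems: simplified, optimized, and derandomized. \emph{SIAM J. Comput.}, 39(4), 2010.

\bibitem{KT} J.~Katz and L.~Trevisan. On the efficiency of local decoding procedures for error-correcting codes. In \emph{Proc. STOC}, 2000.

\bibitem{LSV} A.~Lubotzky, B.~Samuels and U.~Vishne. Explicit constructions of Ramanujan complexes of type $\tilde A_d$. \emph{European J. Combin.}, 26(6), 2005.

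\bibitem{Mon} A.~Montanari. Estimating random variables from random sparse observations. \emph{European Trans. Telecommun.}, 19(4), 2008.

\bibitem{vN} J.~von Neumann. Probabilistic logics and the synthesis of reliable organisms from unreliable components. In \emph{Automata Studies}, 1956.

\bibitem{RT} P.~Raghavendra and N.~Tan. Approximating CSPs with global cardinality constraints using SDP hierarchies. In \emph{Proc. SODA}, 2012.

\bibitem{RRV} S.~Raskhodnikova, N.~Ron-Zewi and N.~Varma. Erasures versus errors in local decoding and property testing. \emph{Random Structures Algorithms}, 59(4), 2021.

\bibitem{RSV} N.~Ron-Zewi, R.~Shaltiel and N.~Varma. Query complexity lower bounds for local list-decoding and hard-core predicates (even for small rate and huge lists). arXiv:2409.01708.

\bibitem{SV} R.~Shaltiel and E.~Viola. Hardness amplification proofs require majority. \emph{SIAM J. Comput.}, 39(7), 2010.

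\bibitem{Tre} L.~Trevisan. List-decoding using the XOR lemma. In \emph{Proc. FOCS}, 2003.

\end{thebibliography}

\end{document}
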